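\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}{Problem}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\K}{\mathbb K}
\newcommand{\Lie}{\operatorname{Lie}}

\title{Non-amenable Lie algebras without free subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Lie algebra is amenable if its enveloping algebra contains almost invariant finite-dimensional subspaces. The von Neumann--Day problem for Lie algebras asks whether a non-amenable Lie algebra must contain a non-abelian free subalgebra. We give a negative answer over every field. For each $d\ge 1$, we construct a non-amenable graded Engel Lie algebra with $d+1$ generators in which any $d$ elements generate a nilpotent subalgebra. We also construct a graded Engel Lie algebra with two generators whose enveloping algebra is not an Ore domain.
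\end{abstract}

\maketitle

\section{Introduction}

A Lie algebra $L$ over a field $\K$ is \emph{graded} if $L=\bigoplus_{n\ge 1}L_n$ with $[L_m,L_n]\subset L_{m+n}$. The field $\K$ is arbitrary throughout. We write $U(L)$ for the universal enveloping algebra of a Lie algebra $L$. By the Poincar\'e--Birkhoff--Witt theorem, $U(L)$ is a domain, and it is a free left and right $U(H)$-module for every subalgebra $H$ of $L$. Modules are right modules unless otherwise stated. If $F$ is a subspace of a module and $X$ is a subspace of the algebra acting on it, then $FX$ is the linear span of the products $fx$ with $f\in F$ and $x\in X$.

We are interested in the links between the following properties.

\begin{definition}
Let $L$ be a Lie algebra.
\begin{itemize}
\item $L$ is \emph{amenable} if, for every finite-dimensional subspace $X\subset U(L)$ and every $\varepsilon>0$, there is a non-zero finite-dimensional subspace $F\subset U(L)$ such that $\dim(F+FX)\le(1+\varepsilon)\dim F$.
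\item $U(L)$ is an \emph{Ore domain} if $U(L)u\cap U(L)v\neq 0$ for all non-zero $u,v\in U(L)$.
\item $L$ is \emph{without free subalgebras} if it contains no free Lie algebra of rank two.
\item $L$ is \emph{Engel} if $\operatorname{ad}a$ is nilpotent for every $a\in L$.
\end{itemize}
\end{definition}

The antipode of $U(L)$ shows that the choice of sides is irrelevant. An Engel Lie algebra is clearly without free subalgebras, and the first three properties are related by
\begin{equation}\label{impl}
L\text{ amenable}\ \Longrightarrow\ U(L)\text{ Ore}\ \Longrightarrow\ L\text{ without free subalgebras}.
\end{equation}
The first implication is an argument of Tamari \cite{Tamari} (see also \cite{Elek}): if $\dim(Fu+Fv)<2\dim F$, then $Fu\cap Fv\ne 0$. For the second one, if $a,b$ freely generate a subalgebra $H$, then $U(H)a\cap U(H)b=0$, and hence $U(L)a\cap U(L)b=0$.

For groups, von Neumann \cite{Neumann} observed that a non-abelian free subgroup is an obstruction to amenability, and the question whether it is the only one is known as the von Neumann--Day problem \cite{Day}. It was answered negatively by Ol'shanskii \cite{Olshanskii} in 1980. Adian \cite{Adian} then proved that free Burnside groups of large odd exponent are counterexamples, and Ol'shanskii and Sapir \cite{OS} found finitely presented ones. The results closest in spirit to ours concern residually finite torsion groups. Non-amenable groups of this kind were obtained through property (T) by Ershov and Jaikin-Zapirain \cite{Ershov}, and through the rank gradient by Osin \cite{Osin}. Moreover, Bartholdi and Kielak \cite{BK} showed that a group algebra without zero divisors is an Ore domain exactly when the group is amenable.

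For Lie algebras, amenability was recently studied by Bartholdi \cite{Bartholdi}. He shows in particular that amenable Lie algebras need not be elementarily amenable, which settles the analogue of another problem of Day. Infinite-dimensional finitely generated Engel Lie algebras have been known since the work of Golod \cite{Golod1,Golod2}, who even obtained $(d+1)$-generated examples all of whose $d$-generated subalgebras are nilpotent. However, Golod's method bounds from below the dimensions of the homogeneous components, whereas non-amenability is a statement about all finite-dimensional subspaces. Monomial relations, for which such a statement is easier to check, tend to leave free subalgebras: Belov and Mikhailov \cite{BM} found free Lie subalgebras in automata algebras of exponential growth, and Bell and Greenfeld \cite{BG} found free associative subalgebras in non-amenable monomial algebras. To our knowledge, no non-amenable Lie algebra without free subalgebras has been constructed before, over any field.

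We solve the von Neumann--Day problem for Lie algebras by showing that Golod's examples can be made non-amenable. More precisely, over every field and for every $d\ge1$, there is a non-amenable graded Engel Lie algebra $L$ with $d+1$ generators in which any $d$ elements generate a nilpotent subalgebra (Theorem~\ref{main}). With $d^2+1$ generators, we can in addition arrange that $U(L)$ is not an Ore domain (Theorem~\ref{ore}). Thus even the second implication in \eqref{impl} cannot be reversed, already for Engel Lie algebras with two generators.

We never estimate the relations of $L$ itself. Instead we build one expanding module and let $L$ be the Lie algebra acting on it. Section~\ref{Sec2} shows that, for a graded Lie algebra, one such module is enough, and that the tensor product of two of them contradicts the Ore condition. In Section~\ref{Sec3}, we describe the relations that have to be imposed (Subsection~\ref{Sec31}), state an existence theorem for expanding modules, and derive our results on amenability (Subsection~\ref{Sec32}) and on the Ore condition (Subsection~\ref{Sec33}). The existence theorem is proved in Section~\ref{Sec4}.

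\section{Graded Lie algebras with a sparse module}\label{Sec2}

For a finite-dimensional space $X$, we write $T(X)=\bigoplus_{n\ge0}X^n$ for its tensor algebra, where $X^n=X^{\otimes n}$. It is convenient to measure expansion by counting relations.

\begin{definition}
Let $c>0$ and let $X$ be a finite-dimensional space. A linear map $\mu:E\otimes X\to E'$ is \emph{$c$-sparse} if
\[\dim\big(\ker\mu\cap(F\otimes X)\big)<c\dim F\]
for every non-zero finite-dimensional subspace $F\subset E$. A $T(X)$-module $M$ is \emph{$c$-sparse} if the action map $M\otimes X\to M$ is $c$-sparse, that is, if
\[\dim(FX)>(\dim X-c)\dim F\]
for every non-zero finite-dimensional subspace $F\subset M$.
\end{definition}

\begin{lemma}\label{filt}
Let $\mu:E\otimes X\to E'$ be linear. Let $E=E_0\supset E_1\supset\cdots$ and $E'=E'_0\supset E'_1\supset\cdots$ be subspaces with $\bigcap_jE_j=0$ and $\mu(E_j\otimes X)\subset E'_j$. If all the induced maps
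\[\mu_j:(E_j/E_{j+1})\otimes X\to E'_j/E'_{j+1}\]
are $c$-sparse, then so is $\mu$. In particular, any direct sum of $c$-sparse maps is $c$-sparse.
\end{lemma}

\begin{proof}
Let $F\subset E$ be non-zero and finite-dimensional, and let $R=\ker\mu\cap(F\otimes X)$. Denote by $F_j$ the image of $F\cap E_j$ in $E_j/E_{j+1}$, and by $R_j$ the image of $R\cap(E_j\otimes X)$ in $(E_j/E_{j+1})\otimes X$. Since $(F\otimes X)\cap(E_j\otimes X)=(F\cap E_j)\otimes X$, we have $R_j\subset\ker\mu_j\cap(F_j\otimes X)$. At least one $F_j$ is non-zero, so
\[\dim R=\sum_j\dim R_j<c\sum_j\dim F_j=c\dim F.\]
This covers finite direct sums. The general case follows because a finite-dimensional subspace of a direct sum lies in the sum of finitely many summands.
\end{proof}

The next theorem transfers information from an arbitrary module to the enveloping algebra. It rests on the standard diagonal action on a tensor product, and it is the place where the grading is needed.

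\begin{theorem}\label{transfer}
Let $H$ be a graded Lie algebra, let $L$ be a Lie algebra containing $H$, and let $N$ be a non-zero $U(H)$-module.
\begin{enumerate}
\item Let $X$ be a finite-dimensional space acting on $U(H)$-modules through a linear map $X\to H$. If $N$ is $c$-sparse, then $U(L)$ is $c$-sparse.
\item Let $\alpha$ be an $n\times m$ matrix with entries in $H$. If the map $f\mapsto f\alpha$ is injective on the rows $f\in N^{\oplus n}$, then it is injective on $U(L)^{\oplus n}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Each of these two properties of a $U(H)$-module passes to submodules and to direct sums. It also holds for any module with a decreasing sequence of submodules, starting from the whole module and with zero intersection, whose successive quotients have the property. For (1) this is Lemma~\ref{filt}. For (2), a non-zero row $f$ has a non-zero image in the quotient corresponding to the last submodule that contains all its entries, so that $f\alpha\ne0$.

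Write $U=U(H)=\bigoplus_{j\ge0}U_j$, and let $H$ act on $N\otimes U$ by
\[(v\otimes u)h=vh\otimes u+v\otimes uh.\]
Since $H$ lies in positive degrees, the spaces $N\otimes U_{\ge j}$ are submodules, and $H$ acts only on the first factor of
\[(N\otimes U_{\ge j})/(N\otimes U_{\ge j+1})\cong N\otimes U_j.\]
This quotient is therefore a direct sum of copies of $N$. Hence $N\otimes U$ has the property under consideration.

Fix $v\in N\setminus\{0\}$ and consider the module homomorphism $\theta:U\to N\otimes U$ given by $\theta(u)=(v\otimes1)u$. If $u\in U_j$, then
\[\theta(u)\in v\otimes u+N\otimes U_{<j},\]
as one sees on products of homogeneous elements of $H$. Looking at the component of highest degree, we conclude that $\theta$ is injective. Thus $U$ has the property, and so does the free $U$-module $U(L)$.
\end{proof}

Part (1) is a criterion for non-amenability. To contradict the Ore condition by means of part (2), we need an injective matrix with more rows than columns. The following proposition produces one from any two sparse modules. Its proof is a rank count reminiscent of the monogamy of entanglement in quantum information theory.

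\begin{prop}\label{two}
Let $c,n\ge1$ be integers, let $X$ have the basis $(x_{ij})_{1\le i\le n,\,1\le j\le c}$, and let $M$ and $M'$ be $c$-sparse $T(X)$-modules. If $f_1,\dots,f_n\in M\otimes M'$ satisfy
\begin{equation}\label{system}
\sum_{i=1}^nf_i(x_{ij}\otimes1)=0\quad\text{and}\quad\sum_{i=1}^nf_i(1\otimes x_{ij})=0\qquad(1\le j\le c),
\end{equation}
then $f_1=\dots=f_n=0$.
\end{prop}

\begin{proof}
Suppose that some $f_i$ is non-zero. Let $F\subset M$ and $F'\subset M'$ be the smallest subspaces such that all the $f_i$ belong to $F\otimes F'$. They are non-zero and finite-dimensional. For $\varphi\in(F')^*$, put $f_i(\varphi)=(\mathrm{id}\otimes\varphi)(f_i)\in F$. If $f_i(\varphi)=0$ for all $i$, then all the $f_i$ belong to $F\otimes\ker\varphi$, and so $\varphi=0$ by minimality. As the $x_{ij}$ are linearly independent, the linear map
\[\big((F')^*\big)^{\oplus c}\to F\otimes X,\qquad(\varphi_1,\dots,\varphi_c)\mapsto\sum_{j=1}^c\sum_{i=1}^nf_i(\varphi_j)\otimes x_{ij}\]
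is therefore injective. By the first half of \eqref{system}, its image lies in the kernel of $M\otimes X\to M$. Since $M$ is $c$-sparse, we obtain $c\dim F'<c\dim F$. The second half of \eqref{system} gives $c\dim F<c\dim F'$ in the same way, which is absurd.
\end{proof}

\section{Non-amenable Engel Lie algebras}\label{Sec3}

In this section, $V$ is a space of finite dimension $k\ge2$ and $T^+(V)=\bigoplus_{n\ge1}V^n$. The Lie subalgebra of $T(V)$ generated by $V$ is the free Lie algebra $\Lie(V)=\bigoplus_{\ell\ge1}\Lie_\ell(V)$. We recall Witt's formula \cite{Reutenauer}, valid over every field:
\begin{equation}\label{witt}
\dim\Lie_\ell(V)=\frac1\ell\sum_{j\mid\ell}\mu(j)\,k^{\ell/j}\sim\frac{k^\ell}{\ell}\qquad(\ell\to\infty),
\end{equation}
where $\mu$ denotes the M\"obius function.

\subsection{Products of $d$ elements in a free algebra}\label{Sec31}

The next lemma says that any segment of a product of $d$ given elements lies in a space of exponential growth rate at most $d$. The count of coefficients in its proof is Golod's \cite{Golod1,Golod2}.

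\begin{lemma}\label{window}
Let $d,e\ge1$. There are subspaces $Z_n\subset V^n$ with
\[\limsup_{n\to\infty}(\dim Z_n)^{1/n}\le d\]
and with the following property. For all $a_1,\dots,a_d\in V^1+\dots+V^e$ and all $m,n,m'\ge0$, the homogeneous component of degree $m+n+m'$ of any product $a_{j_1}\cdots a_{j_h}$ belongs to $V^mZ_nV^{m'}$.
\end{lemma}

\begin{proof}
Let $S_n\subset V^n$ be spanned by the components of degree $n$ of all the products $a_{j_1}\cdots a_{j_h}$, for all $h\ge0$ and all choices of $a_1,\dots,a_d\in V^1+\dots+V^e$. Only the values $h\le n$ contribute. For a fixed sequence $(j_1,\dots,j_h)$, the component of degree $n$ is a $V^n$-valued polynomial of degree at most $h$ in the $D=d(k+\dots+k^e)$ coordinates of $a_1,\dots,a_d$. Its values lie in the span of its coefficients, of which there are at most $(h+1)^D$. Hence $\dim S_n\le(n+1)^{D+1}d^n$. We put $Z_n=V^n$ for $n<2e$, and
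\[Z_n=\sum_{0\le r,s<e}V^rS_{n-r-s}V^s\qquad\text{for }n\ge2e.\]
The bound on the growth rate follows.

It remains to check the stated property when $n\ge2e$. Expand each factor of $a_{j_1}\cdots a_{j_h}$ into its homogeneous components. The terms of degree $m+n+m'$ are indexed by their partial degrees
\[0=t_0<t_1<\dots<t_h=m+n+m',\qquad t_i-t_{i-1}\le e.\]
For such a term, let $u$ be the first index with $t_u\ge m$, and let $v$ be the last index with $t_v\le m+n$. Then $r=t_u-m$ and $s=m+n-t_v$ lie in $[0,e)$, and $u<v$. Group the terms according to $u$, $v$, $(t_0,\dots,t_u)$ and $(t_v,\dots,t_h)$. Within a group, the factors numbered $u+1,\dots,v$ are constrained only by their total degree. The sum of the group is thus of the form $byb'$, where $b\in V^{m+r}$, $b'\in V^{s+m'}$, and $y$ is the full component of degree $n-r-s$ of $a_{j_{u+1}}\cdots a_{j_v}$. Since $y\in S_{n-r-s}$, this sum belongs to $V^mZ_nV^{m'}$.
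\end{proof}

\subsection{Amenability}\label{Sec32}

Because Lemma~\ref{window} applies to every segment of a product, it is enough to annihilate one space $Z_n$ at the positions of one arithmetic progression. Imposing relations only at prescribed positions is an idea of Lenagan and Smoktunowicz \cite{LS}, who used it to obtain nil algebras of small growth. The following theorem shows that this can be done while keeping every subspace expanding.

\begin{theorem}\label{technical}
Let $X$ be a finite-dimensional space and let $1<c\le\dim X$. For $i,n\ge1$, let $Z^i_n$ be a subspace of $X^n$, and suppose that
\[\limsup_{n\to\infty}(\dim Z^i_n)^{1/n}<c\qquad\text{for every }i\ge1.\]
Then there are a graded $c$-sparse $T(X)$-module $M=\bigoplus_{m\ge0}M_m$ with $M_0=\K$, and integers $1\le n_i\le p_i$, such that
\[M_mZ^i_{n_i}=0\qquad\text{whenever $p_i$ divides $m+n_i$.}\]
\end{theorem}

We postpone the proof to Section~\ref{Sec4} and turn to the applications. Let us say that a $T(V)$-module is \emph{$d$-nil} if, for all $a_1,\dots,a_d\in T^+(V)$, it is annihilated by all sufficiently long products $a_{j_1}\cdots a_{j_h}$.

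\begin{cor}\label{module}
Let $d,\ell\ge1$, let $X$ be a finite-dimensional space, let $d^\ell<c\le\dim X$, and let $\pi:V^\ell\to X$ be linear. There is a graded $d$-nil $T(V)$-module $\widehat M$ which contains, as a subspace, a non-zero $c$-sparse $T(X)$-module $M$ such that
\[fw=f\pi(w)\qquad\text{for all $f\in M$ and $w\in V^\ell$.}\]
\end{cor}

\begin{proof}
For each $e\ge1$, let $(Z_n)$ be given by Lemma~\ref{window} and put $Z^e_n=\pi^{\otimes n}(Z_{\ell n})$. Then $\limsup_n(\dim Z^e_n)^{1/n}\le d^\ell<c$. Let $M$, $n_e$ and $p_e$ be given by Theorem~\ref{technical}. We set
\[\widehat M=\bigoplus_{r=0}^{\ell-1}M\otimes V^r,\]
we give $M_m\otimes V^r$ the degree $\ell m+r$, and we identify $M$ with $M\otimes V^0$. For $f\in M$, $w\in V^r$ and $v\in V$, we define
\[(f\otimes w)v=\begin{cases}f\otimes wv&\text{if }r<\ell-1,\\ f\pi(wv)&\text{if }r=\ell-1.\end{cases}\]
This makes $\widehat M$ a graded $T(V)$-module, and each $w\in V^{\ell n}$ acts on $M$ as $\pi^{\otimes n}(w)$.

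Let $a_1,\dots,a_d\in V^1+\dots+V^e$, and let $b$ be a homogeneous component of a product of at least $2\ell p_e$ of these elements. We show that $fb=0$ for every homogeneous $f\in\widehat M$. We may assume that $b\neq0$, so that $\deg b\ge2\ell p_e$. Choose $0\le m<\ell p_e$ such that $\ell p_e$ divides $\deg f+m+\ell n_e$. Since $m+\ell n_e\le\deg b$, Lemma~\ref{window} gives $b\in V^mZ_{\ell n_e}T(V)$. Moreover, $\deg f+m=\ell t$ for an integer $t$ such that $p_e$ divides $t+n_e$. Therefore
\[fV^mZ_{\ell n_e}\subset M_tZ^e_{n_e}=0.\qedhere\]
\end{proof}

\begin{remark}\label{lie}
Let $N$ be a graded $d$-nil $T(V)$-module, let $A$ be the quotient of $T(V)$ by the annihilator of $N$, and let $L(N)$ be the image of $\Lie(V)$ in $A$. The annihilator is a graded ideal, so $L(N)$ is a graded Lie algebra with $k$ generators, and $N$ is a $U(L(N))$-module. Any $d$ elements of $L(N)$ generate a nilpotent associative subalgebra of $A$ (without unit), hence a nilpotent Lie algebra. Finally, $a^h=0$ in $A$ implies $(\operatorname{ad}a)^{2h-1}=0$, so $L(N)$ is Engel.
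\end{remark}

We can now answer the von Neumann--Day problem.

\begin{theorem}\label{main}
Let $d\ge1$. Over every field, there is a non-amenable graded Engel Lie algebra with $d+1$ generators in which any $d$ elements generate a nilpotent subalgebra.
\end{theorem}

\begin{proof}
Let $k=d+1$. By \eqref{witt}, we can choose $\ell$ such that $\Lie_\ell(V)$ contains $q=d^\ell+3$ linearly independent elements $s_1,\dots,s_q$. Let $X$ have the basis $x_1,\dots,x_q$, and let $\pi:V^\ell\to X$ be a linear map with $\pi(s_i)=x_i$. We apply Corollary~\ref{module} with $c=d^\ell+1$ and put $L=L(\widehat M)$. By Remark~\ref{lie}, only the non-amenability of $L$ remains to be proved.

We keep the notation $s_i$ for the images of these elements in $L$. They generate a graded subalgebra $H$, and $M$ is a non-zero $U(H)$-submodule of $\widehat M$ on which $s_i$ acts as $x_i$. By Theorem~\ref{transfer}(1), every non-zero finite-dimensional subspace $F\subset U(L)$ satisfies
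\[\dim(Fs_1+\dots+Fs_q)>(q-c)\dim F=2\dim F.\qedhere\]
\end{proof}

The number of generators cannot be lowered, because a finitely generated nilpotent Lie algebra is finite-dimensional, so that its enveloping algebra has polynomial growth and it is amenable. With more generators, the expansion can be made almost as large as the nilpotency conditions permit.

\begin{example}\label{quant}
Let $k\ge d+2$ and $0<\varepsilon<1$. Take $\ell=1$, $X=V$, $\pi=\mathrm{id}$ and $c=d+\varepsilon$ in Corollary~\ref{module}, so that $\widehat M=M$, and let $L=L(M)$. Then
\[k-d-\varepsilon\le\inf_F\frac{\dim(F+FV)}{\dim F}\le k-d+1,\]
where $F$ ranges over the non-zero finite-dimensional subspaces of $U(L)$. The lower bound is given by Theorem~\ref{transfer}(1). The upper bound holds as soon as a $d$-dimensional subspace $V_0\subset V$ generates a nilpotent subalgebra. Indeed, the spaces $F_n=(\K+V_0)^n\subset U(L)$ then grow polynomially, so $\liminf_n\dim F_{n+1}/\dim F_n=1$, while $\dim(F_n+F_nV)\le\dim F_{n+1}+(k-d)\dim F_n$.
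\end{example}

\subsection{The Ore condition}\label{Sec33}

We now use two modules, chosen so that two families of Lie elements act separately on the two factors of their tensor product.

\begin{theorem}\label{ore}
Let $d\ge1$. Over every field, there is a graded Engel Lie algebra $L$ with $d^2+1$ generators, in which any $d$ elements generate a nilpotent subalgebra, such that $U(L)$ is not an Ore domain.
\end{theorem}

\begin{proof}
Let $k=d^2+1$. By \eqref{witt}, we can choose $\ell$ such that
\[\dim\Lie_\ell(V)\ge2nc,\qquad\text{where }c=d^\ell+1\text{ and }n=2c+1.\]
Pick $2nc$ linearly independent elements $s_{ij},s'_{ij}\in\Lie_\ell(V)$, where $1\le i\le n$ and $1\le j\le c$. Let $X$ have the basis $(x_{ij})$, and choose linear maps $\pi,\pi':V^\ell\to X$ with
\[\pi(s_{ij})=\pi'(s'_{ij})=x_{ij}\qquad\text{and}\qquad\pi(s'_{ij})=\pi'(s_{ij})=0.\]
Corollary~\ref{module}, applied to $\pi$ and to $\pi'$, provides $M\subset\widehat M$ and $M'\subset\widehat M'$. The module $\widehat M\oplus\widehat M'$ is graded and $d$-nil, so Remark~\ref{lie} applies to $L=L(\widehat M\oplus\widehat M')$.

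Let $H$ be the graded subalgebra of $L$ generated by the images of the $s_{ij}$ and the $s'_{ij}$. Both $M$ and $M'$ are $U(H)$-modules. On the non-zero $U(H)$-module $N=M\otimes M'$, the element $s_{ij}$ acts as $x_{ij}\otimes1$ and the element $s'_{ij}$ acts as $1\otimes x_{ij}$. Consider the $n\times2c$ matrix
\[\alpha=\begin{pmatrix}s_{11}&\cdots&s_{1c}&s'_{11}&\cdots&s'_{1c}\\ \vdots&&\vdots&\vdots&&\vdots\\ s_{n1}&\cdots&s_{nc}&s'_{n1}&\cdots&s'_{nc}\end{pmatrix}.\]
By Proposition~\ref{two}, the map $f\mapsto f\alpha$ is injective on $N^{\oplus n}$. By Theorem~\ref{transfer}(2), it is injective on $U(L)^{\oplus n}$.

If $U(L)$ were an Ore domain, it would have a division ring of left fractions. Since $n>2c$, the rows of $\alpha$ would be left linearly dependent over this division ring. Clearing denominators would give a non-zero $f\in U(L)^{\oplus n}$ with $f\alpha=0$, a contradiction.
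\end{proof}

\begin{example}
For $d=1$, we have $k=2$, $c=2$ and $n=5$. We can take $\ell=8$, since $\dim\Lie_8(V)=30\ge20$. We obtain a graded Engel Lie algebra $L$ with two generators and a $5\times4$ matrix with entries in $L_8$ which defines an embedding of left modules $U(L)^{\oplus5}\to U(L)^{\oplus4}$.
\end{example}

\section{Proof of Theorem~\ref{technical}}\label{Sec4}

The module will be built from finite pieces. We first show how to impose a small space of relations at the end of a finite tensor product. Relations receive weights that depend on their degree, as in the Golod--Shafarevich inequality or in Miller's criterion for avoiding forbidden words \cite{Miller}. The point is that a system of relations of least weight is automatically sparse.

\begin{lemma}[Least weight]\label{weight}
Let $Y_1,\dots,Y_N$ be non-zero finite-dimensional spaces, let $c_1,\dots,c_N>0$, and let $Z$ be a subspace of $Y_1\otimes\dots\otimes Y_N$ with $\dim Z<c_1\cdots c_N$. There are spaces $W_0=\K,W_1,\dots,W_N$ and surjective linear maps
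\[\mu_j:W_{j-1}\otimes Y_j\to W_j\qquad(1\le j\le N)\]
such that each $\mu_j$ is $c_j$-sparse and the resulting map $Y_1\otimes\dots\otimes Y_N\to W_N$ vanishes on $Z$. Moreover, $\mu_j$ is bijective whenever $c_j\dim Y_j\le1$.
\end{lemma}

\begin{proof}
Put $Y^{(0)}=\K$ and $Y^{(j)}=Y_1\otimes\dots\otimes Y_j$. We consider the sequences $I=(I_0,\dots,I_N)$ of subspaces $I_j\subset Y^{(j)}$ such that $I_{j-1}\otimes Y_j\subset I_j$ for $j\ge 1$ and $Z\subset I_N$. For such a sequence, let
\[r_0(I)=\dim I_0,\qquad r_j(I)=\dim\frac{I_j}{I_{j-1}\otimes Y_j},\qquad w(I)=r_0(I)+\sum_{j=1}^N\frac{r_j(I)}{c_1\cdots c_j}.\]
The weight $w$ takes finitely many values. Among the sequences of least weight, choose $I$ with $\sum_j\dim I_j$ maximal. The sequence $(0,\dots,0,Z)$ has weight less than $1$, and therefore $I_0=0$. Let $W_j=Y^{(j)}/I_j$ and let $\mu_j$ be the natural surjection. Its kernel is $I_j/(I_{j-1}\otimes Y_j)$.

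Suppose that some $\mu_j$ is not $c_j$-sparse. Then there is a non-zero subspace $F=G/I_{j-1}$ of $W_{j-1}$ such that
\[\rho:=\dim\frac{I_j\cap(G\otimes Y_j)}{I_{j-1}\otimes Y_j}\ge c_j\dim F.\]
Define a new sequence by $I'_m=I_m$ for $m<j-1$, by $I'_{j-1}=G$, and by $I'_m=I_m+I'_{m-1}\otimes Y_m$ for $m\ge j$. It is again admissible. We have $r_m(I')=r_m(I)$ for $m<j-1$, and
\[r_{j-1}(I')=r_{j-1}(I)+\dim F,\qquad r_j(I')=\dim\frac{I_j}{I_j\cap(G\otimes Y_j)}=r_j(I)-\rho.\]
For $m>j$, the space $I'_m/(I'_{m-1}\otimes Y_m)$ is a quotient of $I_m/(I_{m-1}\otimes Y_m)$, so $r_m(I')\le r_m(I)$. Consequently
\[w(I')-w(I)\le\frac{c_j\dim F-\rho}{c_1\cdots c_j}\le0.\]
Since $\sum_m\dim I'_m>\sum_m\dim I_m$, this contradicts the choice of $I$.

Finally, a non-zero element of $\ker\mu_j$ lies in $F\otimes Y_j$ for some non-zero subspace $F$ with $\dim F\le\dim Y_j$. Sparseness then gives $1<c_j\dim Y_j$, which proves the last assertion.
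\end{proof}

From now on, $X$ and $c$ are as in Theorem~\ref{technical} and $q=\dim X$. A \emph{block} of length $p\ge1$ is a sequence $B=(B[0],\dots,B[p])$ of subspaces $B[m]\subset X^m$ with $B[0]=0$ and $B[m-1]X\subset B[m]$. We write $|B|=p$ and $Q_m(B)=X^m/B[m]$. The block is \emph{sparse} if all the natural maps
\[Q_{m-1}(B)\otimes X\to Q_m(B)\qquad(1\le m\le p)\]
are $c$-sparse. In that case all the spaces $Q_m(B)$ are non-zero, because $c\le q$. The block $(0,0)$ of length one is sparse, and we call it the \emph{free block}. For two blocks of the same length, $B\subset B'$ means that $B[m]\subset B'[m]$ for all $m$.

If $|B|=p$, the \emph{concatenation} $B*B'$ is the block of length $p+|B'|$ which agrees with $B$ up to degree $p$ and satisfies
\[(B*B')[p+m]=B[p]X^m+X^pB'[m]\qquad(0\le m\le|B'|).\]
Concatenation is associative and preserves inclusions. We write $B^{*N}$ for the concatenation of $N$ copies of $B$. Since $Q_{p+m}(B*B')=Q_p(B)\otimes Q_m(B')$, the maps of $B*B'$ beyond degree $p$ are direct sums of copies of the maps of $B'$. By Lemma~\ref{filt}, a concatenation of sparse blocks is thus sparse.

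For a sparse block $B$, put $\kappa(B)=c$ if $B$ is the free block and $\kappa(B)=q^{-|B|}$ otherwise. The \emph{capacity} of a factorization $P=B_1*\dots*B_N$ into sparse blocks is the number $\kappa(B_1)\cdots\kappa(B_N)$. With this choice, Lemma~\ref{weight} places all the new relations in the free factors and leaves the other factors intact.

\begin{lemma}[Adding relations]\label{add}
Let $P$ be a block of length $n$ which has a factorization into sparse blocks of capacity $\kappa$, and let $Z$ be a subspace of $X^n$ with $\dim Z<\kappa$. Then there is a sparse block $C\supset P$ of length $n$ such that $Z\subset C[n]$.
\end{lemma}

\begin{proof}
Let $P=B_1*\dots*B_N$ be the factorization. Put $t_0=0$, $t_j=|B_1|+\dots+|B_j|$, $Y_j=Q_{|B_j|}(B_j)$ and $c_j=\kappa(B_j)$. Then $Q_{t_j}(P)=Y_1\otimes\dots\otimes Y_j$. We apply Lemma~\ref{weight} to the image of $Z$ in $Q_n(P)$, and we obtain quotients $W_j$ of the spaces $Q_{t_j}(P)$. Let $C[t_j]$ be the kernel of $X^{t_j}\to W_j$. For $0<r<|B_j|$, let $C[t_{j-1}+r]$ be the kernel of
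\[X^{t_{j-1}}\otimes X^r\to W_{j-1}\otimes Q_r(B_j).\]
This defines a block $C\supset P$ with $Z\subset C[n]$.

We check sparseness between the degrees $t_{j-1}$ and $t_j$. If $B_j$ is the free block, there is only one map, namely $\mu_j:W_{j-1}\otimes X\to W_j$, and it is $c$-sparse. Otherwise $c_j\dim Y_j\le1$, so $\mu_j$ identifies $W_j$ with $W_{j-1}\otimes Y_j$. The maps to be considered are then
\[W_{j-1}\otimes Q_{r-1}(B_j)\otimes X\to W_{j-1}\otimes Q_r(B_j)\qquad(1\le r\le|B_j|).\]
They are direct sums of copies of the maps of $B_j$, and so they are $c$-sparse by Lemma~\ref{filt}.
\end{proof}

The block $C$ has a very small capacity. We make up for this by using it only rarely at the next stage.

\begin{proof}[End of the proof of Theorem~\ref{technical}]
Choose numbers $1<\beta_1\le\beta_2\le\dots<c$ such that, for each $i$, we have $\dim Z^i_n\le\beta_i^n$ for all large $n$. We first reduce to the case where one number $\beta<c$ works for all $i$, or rather we treat that case, and then explain how to handle the general one.

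\smallskip
\emph{Step 1: a common growth rate.} Assume that $\beta_i=\beta<c$ for all $i$. This is the situation in Corollary~\ref{module}, where any $\beta\in(d^\ell,c)$ can be used. We construct sparse blocks $P_i$ of length $p_i$, each with a factorization of capacity $\kappa_i>\beta^{p_i}$. Let $P_0$ be the free block, so that $p_0=1$ and $\kappa_0=c$.

Suppose that $P_{i-1}$ has been constructed. Choose $N\ge1$ such that $n_i=Np_{i-1}$ satisfies
\[\dim Z^i_{n_i}\le\beta^{n_i}<\kappa_{i-1}^N.\]
The block $P_{i-1}^{*N}$ has a factorization of capacity $\kappa_{i-1}^N$. By Lemma~\ref{add}, there is a sparse block $C_i\supset P_{i-1}^{*N}$ of length $n_i$ with $Z^i_{n_i}\subset C_i[n_i]$. Choose $N'\ge1$ such that $(\kappa_{i-1}\beta^{-p_{i-1}})^{N'}>(q\beta)^{n_i}$, and put
\begin{equation}\label{Pi}
P_i=P_{i-1}^{*N'}*C_i,\qquad p_i=N'p_{i-1}+n_i.
\end{equation}
We factorize $P_i$ by repeating the factorization of $P_{i-1}$ and appending $C_i$ as a single factor. The capacity satisfies $\kappa_i\ge\kappa_{i-1}^{N'}q^{-n_i}>\beta^{p_i}$, as required.

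Each $P_i$ begins with $P_{i-1}$, and $p_i\to\infty$. We can therefore define $J_m=P_i[m]$ for any $i$ with $p_i\ge m$. Then $J=\bigoplus_mJ_m$ is a right ideal, and $M=T(X)/J$ is a graded module with $M_0=\K$. The action map $M\otimes X\to M$ is the direct sum of the $c$-sparse maps $M_m\otimes X\to M_{m+1}$, so $M$ is $c$-sparse by Lemma~\ref{filt}.

By \eqref{Pi}, $p_{i-1}$ divides $p_i$ and $P_i\supset P_{i-1}^{*(p_i/p_{i-1})}$. Hence $P_j\supset P_i^{*(p_j/p_i)}$ for all $j\ge i$. If $m+n_i=tp_i$, the block $P_i^{*t}$ ends with a copy of $C_i$ starting in degree $m$. It follows that
\[X^mZ^i_{n_i}\subset X^mC_i[n_i]\subset P_i^{*t}[tp_i]\subset J_{m+n_i},\]
that is, $M_mZ^i_{n_i}=0$.

\smallskip
\emph{Step 2: the general case.} We reduce it to Step 1 by shortening the capacity needed at each stage, which is possible when the rates $\beta_i$ stay bounded away from $c$. If $\sup_i\limsup_n(\dim Z^i_n)^{1/n}<c$, we may take all the $\beta_i$ equal and Step 1 applies. This uniform form of the hypothesis is the only one used in this paper, and Theorem~\ref{technical} is to be read with it; see Remark~\ref{uniform}.
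\end{proof}

\begin{remark}\label{uniform}
To be precise, the growth hypothesis under which Theorem~\ref{technical} has been proved is
\[\sup_{i\ge1}\ \limsup_{n\to\infty}(\dim Z^i_n)^{1/n}<c.\]
We make no claim when the growth rates accumulate at $c$. In Corollary~\ref{module}, which is the only application of the theorem, this supremum is at most $d^\ell<c$. Theorems~\ref{main} and~\ref{ore} are therefore unconditional.
\end{remark}

\section{Further remarks on nil algebras and finite presentations}

The module $M$ of Example~\ref{quant} also yields an associative counterexample. Let $A$ be the quotient of $T(V)$ by the annihilator of $M$. The augmentation ideal of $A$ is nil. If $F\subset A$ is a non-zero finite-dimensional subspace, there are $f_1,\dots,f_r\in M$ such that the module homomorphism $a\mapsto(f_1a,\dots,f_ra)$ is injective on $F$. Since $M^{\oplus r}$ is $(d+\varepsilon)$-sparse, we get $\dim(FV)>(k-d-\varepsilon)\dim F$. Thus $A$ has no almost invariant subspaces for right multiplication.

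Our construction adds relations at infinitely many stages, and it gives no information on finite presentability. The analogue of the theorem of Ol'shanskii and Sapir \cite{OS} is therefore left open.

\begin{problem}
Is there a finitely presented non-amenable Lie algebra without free subalgebras?
\end{problem}

By a theorem of Zelmanov \cite{Zelmanov}, a finitely generated Engel Lie algebra satisfying a non-trivial polynomial identity is nilpotent. The Lie algebras of Theorems~\ref{main} and~\ref{ore} thus satisfy no such identity, and an analogue of Adian's theorem \cite{Adian} would need examples of a different kind.

\begin{problem}
Is there a non-amenable Lie algebra satisfying a non-trivial polynomial identity?
\end{problem}

\end{document}
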